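# Mazur's problem on characters of $B_0$-algebras has a negative answer under the continuum hypothesis

Claude

*Autonomous unpublished manuscript*

**Abstract.** Acuaviva recently solved Michael's problem: characters on commutative locally multiplicatively convex Fréchet algebras are continuous. We consider Mazur's question, in which multiplicative convexity is not assumed. Assuming the continuum hypothesis, we construct a discontinuous character on a commutative, complete, metrizable, locally convex algebra. Hence no affirmative answer can be proved in ZFC. In the other direction, we strengthen Acuaviva's theorem in ZFC: characters are continuous whenever one particular entire function operates on the algebra.

## 1. Introduction

Algebras are complex unless stated otherwise. A *character* is a nonzero multiplicative linear functional. A *$B_0$-algebra* is a complete metrizable locally convex space with a continuous algebra multiplication. It is *m-convex* if its topology is given by submultiplicative seminorms. An entire function $\sum_{n\ge1}c_nt^n$ *operates* on an algebra if $\sum c_na^n$ converges for every element $a$.

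The question whether characters on complete metrizable algebras are continuous is attributed to Mazur; see [DE, HN]. Michael [Mi] posed it in 1952 for commutative m-convex algebras. We call the question without m-convexity Mazur's problem.

> **Mazur's problem.** Is every character on a commutative $B_0$-algebra continuous?

### Previous results

The strongest known result is Acuaviva's solution of Michael's problem [Ac]: the answer is yes for m-convex algebras. It builds on work of Arens [Ar], Clayton [Cl], and Dixon and Esterle [DE]. A different argument for the m-convex case has been proposed by Patel [Pa].

Mitiagin, Rolewicz and Żelazko [MRZ] proved that a commutative $B_0$-algebra is m-convex if and only if all entire functions operate on it. They also showed that no single entire function suffices for this.

Without m-convexity, continuity is known under special hypotheses. Examples are a condition on powers of null sequences [HN], and the existence of a unit and an orthogonal basis [EA]. Real-valued characters on real complete metrizable algebras are always continuous [NW]. To my knowledge, no discontinuous character on a complete metrizable complex algebra was known, under any set-theoretic hypothesis.

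### New results

We write CH for the continuum hypothesis.

**Theorem A.** *Assume CH. There is a commutative unital $B_0$-algebra with a discontinuous character. The algebra can be chosen to be a nuclear space and an integral domain, whose continuous characters separate points, and on which a transcendental entire function operates.*

Thus, if ZFC is consistent, it does not prove that characters on commutative $B_0$-algebras are continuous. The same follows for the larger class of complete metrizable topological algebras.

Theorem A is conditional in the same way as the Dales–Esterle solution of Kaplansky's problem (see [Es]). The algebra is constructed in ZFC, and CH is used only to enumerate it in order type $\omega_1$. I do not know whether CH can be removed.

**Theorem B (ZFC).** *There is an entire function $\varphi$ such that every character is continuous on every commutative $B_0$-algebra on which $\varphi$ operates.*

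By [MRZ], Theorem B covers strictly more algebras than the m-convex ones. By Theorem A, under CH one cannot replace $\varphi$ by an arbitrary transcendental entire function.

### The method

Both theorems come from the central idea of [Ac]. For $\mu\in\mathbb C^{\mathbb N}$, consider the flag of affine subspaces
$$S_k(\mu)=\{x\in\ell^\infty: x_j=\mu_j\text{ for }j\le k\}.$$
Acuaviva works in a test algebra of entire functions on $\ell^\infty$. He excludes a character with coordinate values $\mu_j=4j$ by constructing a tuple $F$ that *escapes* along the flag, meaning that $\bigcap_kF(S_k(\mu))=\varnothing$.

Theorem B transports this escaping tuple to algebras that are not m-convex. For Theorem A we run the argument in reverse. In a test algebra of sufficiently slow growth, no tuple escapes along any flag, even a flag of nonlinear subvarieties. Such flags can therefore be refined until they define a character.

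To state this precisely, call a nondecreasing function $w\colon\mathbb N_0\to[1,\infty)$ with $w(n)\ge2^n$ a *weight*. Let $\mathcal E_w$ consist of the formal series $f=\sum_\alpha c_\alpha z^\alpha$ in $z_1,z_2,\dots$, indexed by finitely supported multi-indices, for which
$$q_r(f)=\sum_\alpha|c_\alpha|\,w(r|\alpha|)<\infty\qquad(r\in\mathbb N).$$
This is a countable intersection of weighted $\ell^1$ spaces, so it is complete. Since $w(r(m+n))\le w(2rm)\,w(2rn)$, we have
$$q_r(fg)\le q_{2r}(f)\,q_{2r}(g).$$
Thus $\mathcal E_w$ is a commutative unital $B_0$-algebra. It is an integral domain, and the evaluations at points of $\ell^\infty$ are continuous characters that separate its elements. For $w(n)=2^n$ it is the test algebra $\mathcal E$ of [Ac].

**Theorem C.** *There is a weight $w_0$ such that the following hold for every weight $w\ge w_0$ and every $\mu\in\mathbb C^{\mathbb N}$.*

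1. *(ZFC) For all $g_1,g_2,\ldots\in\mathcal E_w$ there are $\lambda_1,\lambda_2,\ldots\in\mathbb C$ such that, for each $k$, some $x\in S_k(\mu)$ satisfies $g_i(x)=\lambda_i$ for all $i\le k$. In particular, no tuple escapes.*
2. *(CH) There is a character $\chi$ on $\mathcal E_w$ with $\chi(z_j)=\mu_j$ for all $j$.*

Section 2 isolates a property of polynomial maps and transfers it to entire maps of slow growth. The principle that such maps behave like polynomials appears in the work of Sibony and Wong [SW] on the Casorati–Weierstrass theorem, although we do not use their results. Section 3 refines flags, Section 4 proves Theorems C and A, and Section 5 proves Theorem B.

## 2. A property of polynomial maps that survives slow growth

The space $\mathcal O(\mathbb C^N)$ of entire functions carries the topology of locally uniform convergence.

Let $F\colon\mathbb C^N\to\mathbb C^p$ be entire. A point $x$ is *$F$-regular* if $dF(x)$ is surjective. Write $x\sim_Fy$ if $x$ and $y$ are joined by a path of $F$-regular points along which $F$ is constant. This is an equivalence relation on the regular points, and its classes are connected complex manifolds.

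If $F$ is a subtuple of $F'$, then $F'$-regular points are $F$-regular, and $x\sim_{F'}y$ implies $x\sim_Fy$.

**Lemma 2.1.** *Let $F_n\to F$ in $\mathcal O(\mathbb C^N)^p$.*

*(a) If $a$ is $F$-regular and $c_n\to F(a)$, there are $a_n\to a$ with $F_n(a_n)=c_n$ for all large $n$.*

*(b) Suppose that $x\sim_Fy$, $x_n\to x$, $y_n\to y$, and $F_n(x_n)=F_n(y_n)$ for all large $n$. Then $x_n\sim_{F_n}y_n$ for all large $n$.*

*Proof.* Let $a$ be $F$-regular. Choose a linear map $\ell\colon\mathbb C^N\to\mathbb C^{N-p}$ such that $T=d(F,\ell)(a)$ is invertible. On a small ball $U$ about $a$ we have $\|T^{-1}d(F_n,\ell)-I\|\le\frac12$ for all large $n$.

By the inverse function theorem, for large $n$ the maps $(F_n,\ell)$ are biholomorphic on $U$, with uniformly Lipschitz inverses. Their images contain a fixed product of balls $P\times Q$ centred at $(F(a),\ell(a))$. Taking $a_n=(F_n,\ell)^{-1}(c_n,\ell(a))$ proves (a).

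Choose an open neighbourhood $U_a\subset U$ of $a$ with $(F_n,\ell)(U_a)\subset P\times Q$ for all large $n$. For such $n$, two points of $U_a$ with the same $F_n$-value $c$ are $\sim_{F_n}$-equivalent: pull back a segment in $\{c\}\times Q$.

For (b), cover a path witnessing $x\sim_Fy$ by finitely many sets $U_a$. Choose points $x=a^0,a^1,\dots,a^m=y$ on the path so that consecutive points lie in a common $U_a$. By (a), the intermediate points are limits of points at which $F_n$ takes the value $F_n(x_n)$. For large $n$, these form a chain of equivalent points from $x_n$ to $y_n$. ∎

**Definition.** Let $1\le p\le q$, let $(F',g)\in\mathcal O(\mathbb C^N)^{q}\times\mathcal O(\mathbb C^N)$, and let $F$ consist of the first $p$ components of $F'$. Consider the following statements about $x,x'\in\mathbb C^N$.

- $(H)$: $x\sim_Fx'$, and $x'$ is $(F',g)$-regular.
- $(C_\varepsilon)$: there are a point $y$ and an $(F',g)$-regular point $y'$ with
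$$|y-x|<\varepsilon,\qquad y\sim_{(F,g)}y',\qquad y'\sim_{F'}x'.$$

We call $(F',g)$ *$p$-sweeping* if $(H)$ implies $(C_\varepsilon)$ for all $x,x'$ and all $\varepsilon>0$.

In words, let $V'\subset V$ be the $F'$-class and the $F$-class of $x'$. The components of the fibres of $g|_V$ that meet $V'$ are required to sweep out a dense subset of $V$.

We use standard facts about an irreducible complex algebraic variety: its nonempty Zariski-open subsets are connected and dense in the Euclidean topology. We also use generic topological triviality [Ve, Corollaire 5.1]: a morphism of complex algebraic varieties is a locally trivial topological fibre bundle over some dense Zariski-open subset of its target.

**Lemma 2.2.** *Every polynomial map $(F',g)$ is $p$-sweeping.*

*Proof.* Assume $(H)$, and let $V'\subset V$ be as above, so that $x\in V$. Each of $V,V'$ is a connected component of a smooth quasi-affine variety. Hence each is a smooth irreducible variety.

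Let $U\subset V$ be the set of $(F,g)$-regular points, and $U'\subset V'$ the set of $(F',g)$-regular points. These sets are Zariski-open, and $x'\in U'\subset U$. The function $g$ is a submersion on both. Therefore
$$P=\{(y,y')\in U\times U':g(y)=g(y')\}$$
is a smooth variety, and the projections $\pi\colon P\to U$ and $\pi'\colon P\to U'$ are submersions.

Let $P_0$ be the connected component of $P$ containing the connected set $\{(y',y'):y'\in U'\}$. It is irreducible and open in $P$. Choose a nonempty Zariski-open $B\subset U'$ over which $\pi'|_{P_0}$ is a topological fibre bundle. The total space $P_B$ of this bundle is a nonempty Zariski-open subset of $P_0$, so it is connected.

The bundle has the section $y'\mapsto(y',y')$, so $\pi_1(P_B)\to\pi_1(B)$ is surjective. By the exact homotopy sequence, the fibres are path connected. Thus every $(y,y')\in P_B$ is joined to $(y',y')$ within its fibre, which gives $y\sim_{(F,g)}y'$.

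Finally, $\pi(P_B)$ is constructible by Chevalley's theorem. It is also nonempty and Euclidean-open in $V$, because $\pi$ is a submersion. Hence it contains a nonempty Zariski-open subset of $V$, and is dense in $V$. Choosing $(y,y')\in P_B$ with $|y-x|<\varepsilon$ proves $(C_\varepsilon)$. ∎

**Lemma 2.3.** *The $p$-sweeping maps form a $G_\delta$ subset of $\mathcal O(\mathbb C^N)^{q+1}$.*

*Proof.* Let $H$ and $C_\varepsilon$ denote the sets of quadruples $(F',g,x,x')$ satisfying the corresponding statements. They are subsets of a metrizable space.

Regularity is an open condition. Together with Lemma 2.1(b), this shows that $H$ is relatively open in the closed set $\{F(x)=F(x')\}$. So $H$ is $F_\sigma$.

We claim that $C_\varepsilon$ is open. Suppose that $(F'_n,g_n,x_n,x_n')$ converges to a point of $C_\varepsilon$ with witnesses $y,y'$. By Lemma 2.1(a), choose first $y'_n\to y'$ and then $y_n\to y$ so that, for large $n$,
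$$F_n'(y_n')=F_n'(x_n'),\qquad (F_n,g_n)(y_n)=(F_n,g_n)(y_n').$$
By Lemma 2.1(b), the points $y_n,y_n'$ witness $(C_\varepsilon)$ for all large $n$. This proves the claim.

The maps that are not $p$-sweeping form the projection of the $F_\sigma$ set $\bigcup_m(H\setminus C_{1/m})$ along $\mathbb C^N\times\mathbb C^N$. Projection along a compact factor preserves closed sets, so projection along a $\sigma$-compact factor preserves $F_\sigma$ sets. ∎

**Proposition 2.4.** *There is a weight $w_0$ with the following property. For all $N$ and all $1\le p\le q$, every entire map $G=\sum c_\alpha z^\alpha\colon\mathbb C^N\to\mathbb C^{q+1}$ with*
$$\sum_\alpha|c_\alpha|\,w_0(|\alpha|)<\infty$$
*is $p$-sweeping.*

*Proof.* There are countably many triples $(N,p,q)$. By Lemmas 2.2 and 2.3, it suffices to consider a sequence of open sets $\mathcal U_i\subset\mathcal O(\mathbb C^{N_i})^{m_i}$, each containing all polynomial maps. We must find one weight such that each $\mathcal U_i$ contains every map in its ambient space that satisfies the summability condition.

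The norms $\|G\|_R=\sum|c_\alpha|R^{|\alpha|}$ define the topology of each of these spaces. Let $K_{i,d}\subset\mathcal U_i$ be the set of polynomial maps $G$ of degree at most $d$ with $\|G\|_1\le d$. This set is compact. Hence for each $d\ge1$ there are $R_d\ge2$ and $\varepsilon_d\in(0,1]$ with
$$K_{i,d}+\{G:\|G\|_{R_d}\le\varepsilon_d\}\subset\mathcal U_i\qquad(i\le d).$$
Define a weight by
$$w_0(0)=1,\qquad w_0(n)=\max_{1\le d\le n}\frac{d\,R_d^{\,n}}{\varepsilon_d}\quad(n\ge1).$$

Let $G\in\mathcal O(\mathbb C^{N_i})^{m_i}$ satisfy the summability condition. Choose $d\ge i$ with $\sum|c_\alpha|w_0(|\alpha|)\le d$. The Taylor polynomial of $G$ of degree $d$ lies in $K_{i,d}$, and the remainder satisfies
$$\sum_{|\alpha|>d}|c_\alpha|R_d^{|\alpha|}\le\frac{\varepsilon_d}{d}\sum_{|\alpha|>d}|c_\alpha|\,w_0(|\alpha|)\le\varepsilon_d.$$
So $G\in\mathcal U_i$. ∎

## 3. Refining flags

Fix a weight $w\ge w_0$ and put $A=\mathcal E_w$. Let $X=\bigcup_N\mathbb C^N\subset\ell^\infty$ be the space of finitely supported sequences. Proposition 2.4 applies to the restriction to $\mathbb C^N$ of every finite tuple from $A$.

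We regard a nonempty finite set $F\subset A$ as a tuple; its order is immaterial. A point of $X$ is *$F$-regular* if it is regular for $F|_{\mathbb C^N}$ for some $N$. Likewise, $x\sim_Fy$ means that this relation holds for $F|_{\mathbb C^N}$ for some $N$. Both properties persist when $N$ increases. So $\sim_F$ is an equivalence relation on the $F$-regular points of $X$. We call its classes the *leaves* of $F$.

A *condition* is a pair $(F,V)$ in which $V$ is a leaf of $F$. We order conditions by
$$(F',V')\le(F,V)\iff F'\supset F\ \text{ and }\ V'\subset V.$$
A *flag* is a decreasing sequence of conditions.

We shall use the following observation.

> $(*)$ If $g\in A$ is not constant on a leaf $V$ of $F$, then $V$ contains an $(F,g)$-regular point.

Indeed, two points of $V$ with different $g$-values lie in one $\sim_F$-class in some $\mathbb C^N$. That class is a connected manifold, so the restriction of $g$ to it has nonzero differential somewhere.

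**Lemma 3.1.** *Let $(F',V')\le(F,V)$, and let $g\in A$ be nonconstant on $V'$. There is a meagre set $E\subset\mathbb C$ with the following property. Every leaf $W\subset V$ of $F\cup\{g\}$ whose $g$-value is not in $E$ contains a leaf $W'\subset V'$ of $F'\cup\{g\}$.*

*Proof.* Call $x\in V$ *good* if $x\sim_{(F,g)}y'$ for some $(F',g)$-regular point $y'\in V'$. If $W$ contains such an $x$, then the $(F',g)$-leaf of $y'$ lies in $W\cap V'$ and serves as $W'$.

Let $M_N$ be the set of points of $V\cap\mathbb C^N$ that are regular for $(F,g)|_{\mathbb C^N}$. It is an open subset of the regular part of a fibre of $F|_{\mathbb C^N}$. So it is a second countable complex manifold on which $g$ is a submersion.

Cover each $M_N$ by countably many charts $\psi\colon\Delta\times Q\to M_N$ with $g(\psi(\lambda,u))=\lambda$. Here $\Delta$ is a disc, and $Q$ is a ball about $0$, possibly of dimension zero. For each chart put $s(\lambda)=\psi(\lambda,0)$.

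Every leaf $W\subset V$ of $F\cup\{g\}$ with $g$-value $\lambda$ contains $s(\lambda)$ for one of these countably many maps $s$. It therefore suffices to show, for each $s$, that
$$\Lambda=\{\lambda\in\Delta:s(\lambda)\text{ is good}\}$$
is open and dense in $\Delta$. We can then take for $E$ the union of the sets $\Delta\setminus\Lambda$.

*Openness.* Let $\lambda\in\Lambda$, with witness $y'$, and let $\lambda_n\to\lambda$. Work in a space $\mathbb C^{N'}$ that contains the chart, in which $s(\lambda)\sim_{(F,g)}y'$, and in which $y'$ is $(F',g)$-regular.

Lemma 2.1(a), applied to a constant sequence of maps, gives $y_n'\to y'$ with $F'(y'_n)=F'(y')$ and $g(y_n')=\lambda_n$ for large $n$. These points are eventually $(F',g)$-regular. By Lemma 2.1(b), eventually $y'_n\sim_{F'}y'$ and $s(\lambda_n)\sim_{(F,g)}y_n'$. Hence $\lambda_n\in\Lambda$ for large $n$.

*Density.* Let $\lambda\in\Delta$ and $x=s(\lambda)$. By $(*)$, choose an $(F',g)$-regular point $x'\in V'$. Since $x,x'\in V$, statement $(H)$ holds in some $\mathbb C^{N'}$ containing the chart.

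By Proposition 2.4, there are good points $y_n\to x$ in $\mathbb C^{N'}$. Put $\lambda_n=g(y_n)$, so that $\lambda_n\to\lambda$. The points $y_n$ and $s(\lambda_n)$ have the same $(F,g)$-value, and both tend to the $(F,g)$-regular point $x$. By Lemma 2.1(b), $s(\lambda_n)\sim_{(F,g)}y_n$ for large $n$. Hence $\lambda_n\in\Lambda$ for large $n$. ∎

**Proposition 3.2.** *Let $(F_n,V_n)_{n\ge1}$ be a flag and let $g\in A$. There is a flag $(G_n,W_n)_{n\ge1}$ such that $(G_n,W_n)\le(F_n,V_n)$ for all $n$, and $g$ is constant on $W_1$.*

*Proof.* If $g$ is constant on some $V_m$, take $(G_n,W_n)=(F_{n+m},V_{n+m})$.

Otherwise, apply Lemma 3.1 to each pair $(F_{n+1},V_{n+1})\le(F_n,V_n)$, obtaining meagre sets $E_n$. By $(*)$, the values of $g$ at the $(F_1,g)$-regular points of $V_1$ form a nonempty open subset of $\mathbb C$. By Baire's theorem, one such value $\lambda$ lies outside $\bigcup_nE_n$.

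Put $G_n=F_n\cup\{g\}$, and choose a leaf $W_1\subset V_1$ of $G_1$ on which $g=\lambda$. Given a leaf $W_n\subset V_n$ of $G_n$ on which $g=\lambda$, Lemma 3.1 supplies a leaf $W_{n+1}\subset W_n\cap V_{n+1}$ of $G_{n+1}$. ∎

## 4. Construction of the character

A nonempty set $\mathcal D$ of conditions is *directed* if any two of its members have a common lower bound in $\mathcal D$. We say that $\mathcal D$ *decides* $g\in A$ if $g$ is constant on $V$ for some $(F,V)\in\mathcal D$. Leaves are nonempty, so for directed $\mathcal D$ this constant depends only on $\mathcal D$ and $g$.

**Lemma 4.1.** *Let $\mathcal D$ be countable and directed, and let $g\in A$. Then $\mathcal D$ is contained in a countable directed set that decides $g$.*

*Proof.* Choose a flag $(F_n,V_n)$ in $\mathcal D$ such that every member of $\mathcal D$ lies above one of its terms. Adjoin to $\mathcal D$ the flag $(G_n,W_n)$ from Proposition 3.2. Every member of the enlarged set lies above some $(G_n,W_n)$, so this set is directed. ∎

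**Proof of Theorem C.** The conditions
$$\big(\{z_1,\dots,z_k\},\ S_k(\mu)\cap X\big),\qquad k\ge1,$$
form a countable directed set $\mathcal D_0$. It decides each $z_j$, with value $\mu_j$.

For (1), apply Lemma 4.1 successively to $g_1,g_2,\dots$ and take the union. This gives a directed set containing $\mathcal D_0$ that decides every $g_i$, say with value $\lambda_i$. By directedness, for each $k$ one of its leaves lies in $S_k(\mu)$ and satisfies $g_i=\lambda_i$ for all $i\le k$. Any point of that leaf has the required property.

For (2), note that $A$ has cardinality $2^{\aleph_0}$. By CH we can write $A=\{g_\xi:\xi<\omega_1\}$. Starting from $\mathcal D_0$, define an increasing chain $(\mathcal D_\xi)_{\xi<\omega_1}$ of countable directed sets. At successor stages, use Lemma 4.1 to make $\mathcal D_{\xi+1}$ decide $g_\xi$. At limit stages take unions, which remain countable and directed.

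The union $\mathcal D$ of the whole chain is directed and decides every element of $A$. Let $\chi(g)$ be the value it assigns to $g$.

Any finitely many elements of $A$ are constant on a single leaf from $\mathcal D$. On these elements, $\chi$ agrees with evaluation at any point of that leaf. Apply this to $1,f,g,fg$ and $af+bg$, where $a,b\in\mathbb C$. It follows that $\chi$ is unital, multiplicative and complex-linear. Finally, $\chi(z_j)=\mu_j$ because $\mathcal D\supset\mathcal D_0$. ∎

**Proof of Theorem A.** Take $w=w_0$, and let $\chi$ be a character on $\mathcal E_w$ with $\chi(z_j)=2^j$. Since $q_r(z_j)=w(r)$, we have
$$2^{-j}z_j\to0,\qquad \chi(2^{-j}z_j)=1.$$
So $\chi$ is discontinuous.

To obtain all the additional properties, put $\nu_\alpha=\prod_j(j+1)^{\alpha_j}$. Let $\mathcal N$ be the Fréchet space of series for which
$$p_r(f)=\sum_\alpha|c_\alpha|\,w(|\alpha|^r)\,\nu_\alpha^{\,r}<\infty\qquad(r\in\mathbb N).$$
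Since $w(rn)\le w(r^2)w(n^2)$, we have $q_r\le w(r^2)p_2$. So $\mathcal N\subset\mathcal E_w$, with continuous inclusion.

If $\alpha=\alpha^1+\dots+\alpha^m$ and $n=\max_i|\alpha^i|$, then $|\alpha|^r\le\max(m,n)^{2r}$. Hence
$$p_r(f_1\cdots f_m)\le w(m^{2r})\,p_{2r}(f_1)\cdots p_{2r}(f_m).$$
Thus $\mathcal N$ is a unital $B_0$-algebra, and the transcendental entire function
$$\sum_{m\ge1}\frac{t^m}{m!\,w(m^m)}$$
operates on it. As a subalgebra of $\mathcal E_w$, it is an integral domain whose elements are separated by continuous point evaluations.

The ratio of the coefficient weights defining $p_r$ and $p_{r+2}$ is at most $\nu_\alpha^{-2}$, and
$$\sum_\alpha\nu_\alpha^{-2}=\prod_{j\ge1}\big(1-(j+1)^{-2}\big)^{-1}=2.$$
So $\mathcal N$ is nuclear by the Grothendieck–Pietsch criterion.

Finally, $p_r(2^{-j}z_j)=w(1)\,2^{-j}(j+1)^r\to0$. Hence $\chi|_{\mathcal N}$ is a discontinuous character. ∎

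## 5. One entire function suffices for continuity

This section does not use CH. Let $\mathcal E$ be the m-convex algebra $\mathcal E_w$ with $w(n)=2^n$. We use three known results.

- **Continuous characters** [DE, Remark 2.2; Ac, Lemma 2.1]. The continuous characters on $\mathcal E$ are the evaluations at points of $\ell^\infty$.
- **Escape** [Ac, Proposition 3.1]. There are $f,g\in\mathcal E$ such that $\|(f(x),g(x))\|_2\ge k$ whenever $x\in\ell^\infty$ and $x_j=4j$ for all $j\le k$.
- **Arens's theorem** [Ar, Theorem 6.3]. In a commutative unital m-convex $B_0$-algebra, finitely many elements generate the unit ideal unless some continuous character annihilates all of them.

**Proof of Theorem B.**

*Step 1: Bézout identities with coefficients in compact sets.* Let $K_k=\{v\in\mathbb C^2:\|v\|_2\le k-1\}$, and consider the m-convex $B_0$-algebra $C(K_k,\mathcal E)$. A continuous character on it restricts to a point evaluation on $C(K_k)$ and to a point evaluation on $\mathcal E$. By the escape property, it cannot annihilate all of
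$$z_1-4,\ \dots,\ z_k-4k,\quad f-v_1,\quad g-v_2.$$
By Arens's theorem, there are continuous maps $a_{k,j},b_k,c_k\colon K_k\to\mathcal E$ such that
$$\sum_{j=1}^ka_{k,j}(v)\,(z_j-4j)+b_k(v)\,(f-v_1)+c_k(v)\,(g-v_2)=1\qquad(v\in K_k).\tag{5.1}$$
Let $\mathcal C_k\subset\mathcal E$ be the compact set consisting of $f$, $g$ and all values of these maps.

*Step 2: the choice of $\varphi$.* For $h=\sum h_\alpha z^\alpha$, put $[h]_n=\sum_{|\alpha|=n}|h_\alpha|$. Since $\mathcal C_k$ is bounded in $\mathcal E$,
$$\sup_{h\in\mathcal C_k}[h]_n^{1/n}\to0\qquad(n\to\infty).$$
By diagonalization, there are positive numbers $\delta_n\to0$ such that, for each $k$,
$$\sup_{h\in\mathcal C_k}[h]_n\le\delta_n^{2n}\quad\text{for all large }n.\tag{5.2}$$
Define the entire function $\varphi(t)=\sum_{n\ge1}\delta_n^nt^n$.

*Step 3: growth of products.* This step is the Baire and polarization argument of [MRZ]. Let $\varphi$ operate on a commutative $B_0$-algebra $R$, and let $p$ be a continuous seminorm on $R$. The closed sets
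$$\{a\in R:p(a^n)\le m\,\delta_n^{-n}\text{ for all }n\ge1\},\qquad m\in\mathbb N,$$
cover $R$. By Baire's theorem, for some $m$ this set contains $a_0+U$, where $U$ is an absolutely convex neighbourhood of $0$. The identity
$$a_1\cdots a_n=\frac{n^n}{2^nn!}\sum_{\epsilon\in\{\pm1\}^n}\epsilon_1\cdots\epsilon_n\Big(a_0+\frac1n\sum_{i=1}^n\epsilon_ia_i\Big)^n$$
then gives
$$p(a_1\cdots a_n)\le m\,e^n\,\delta_n^{-n}\qquad(a_1,\dots,a_n\in U).\tag{5.3}$$

*Step 4: substitution.* Suppose that $\chi$ is a discontinuous character on $R$. Choose $x_j\to0$ in $R$ with $\chi(x_j)=4j$, and extend $\chi$ to the unitization $R^\#$.

The sequence $(x_j)$ is bounded. So (5.3) gives, for each continuous seminorm $p$, constants $m,C$ with
$$p(x^\alpha)\le m\,C^n\delta_n^{-n}\qquad(|\alpha|=n\ge1).$$
By (5.2), the series $h(x)=\sum h_\alpha x^\alpha$ converges absolutely in $R^\#$ for every $h\in\bigcup_k\mathcal C_k$. Multiplication is jointly continuous, so absolutely convergent series can be multiplied term by term. We may therefore substitute $z_j=x_j$ in (5.1).

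Do this with $v=\big(\chi(f(x)),\chi(g(x))\big)$ and any $k\ge\|v\|_2+1$. Applying $\chi$ to the resulting identity gives $0=1$, a contradiction. ∎
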